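\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ques}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\BS}{\operatorname{BS}}
\newcommand{\Comm}{\operatorname{Comm}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}

\title[Automatic one-relator groups]{A one-relator group is automatic exactly when it has a convex length function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which finitely generated one-relator groups are automatic. They are those that carry a positive, homogeneous, conjugation-invariant length function which is strictly convex on every subgroup isomorphic to $\Z^2$. Equivalently, they contain neither a Baumslag-Solitar group $\BS(m,n)$ with $|m|\neq|n|$ nor a certain finite configuration of commuting elements. It follows that automaticity of one-relator groups is decidable, that it is a quasi-isometry invariant among them, and that every CAT(0) one-relator group is automatic.
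\end{abstract}

\maketitle

\section{Introduction}

Magnus solved the word problem for one-relator groups, and Newman's spelling theorem shows that those with torsion are hyperbolic (see \cite{LS77}). The geometry of the torsion-free ones has come into view only recently. Gersten's conjecture, that a one-relator group without Baumslag-Solitar subgroups is hyperbolic, is proved in \cite{OA1}, and such groups are shown to be virtually special in \cite{OA2}. Kharlampovich and Miasnikov then proved that every torsion-free one-relator group is hyperbolic relative to a canonical family of subgroups \cite{KM1}, and analysed these subgroups in their solution of the isomorphism problem \cite{KM2}.

Baumslag asked whether a one-relator group must be Hopfian, residually finite or automatic when its relator is a commutator \cite[OR7, OR8]{BMS98}. Wang and Zhang \cite{WZ26} gave negative answers, using groups that retract onto $\BS(m,m+1)$. Behind the third of these questions lies a general one, which goes back to Gersten's problem list \cite{Ge92b}; see also \cite{GW19}.

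\begin{ques}\label{ques:main}
Which one-relator groups are automatic? Can this be decided from the relator?
\end{ques}

A subgroup $\BS(m,n)$ with $|m|\ne|n|$ is an obstruction \cite{Ge92a}. Gardam and Woodhouse \cite{GW19} showed that it is not the only one, by finding the snowflake groups of Brady and Bridson \cite{BB00} inside one-relator groups. Both obstructions are seen by the Dehn function. A subtler one occurs in Gersten's free-by-cyclic group \cite{Ge94}, which has quadratic Dehn function, but which Bridson and Reeves have announced is not automatic. To our knowledge no complete criterion was known. We give two, and so answer both parts of Question~\ref{ques:main}.

\begin{defn}\label{def:length}
A \emph{convex length function} on a group $G$ is a map $\ell:G\to[0,\infty)$ such that
\begin{enumerate}
\item[(L1)] $\ell(hg^nh^{-1})=|n|\,\ell(g)$ for all $g,h\in G$ and $n\in\Z$;
\item[(L2)] $\ell(g)>0$ if $g$ has infinite order;
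\item[(L3)] $\ell(gh)<\ell(g)+\ell(h)$ if $\langle g,h\rangle\cong\Z^2$.
\end{enumerate}
\end{defn}

\begin{defn}\label{def:snow}
An element of infinite order is \emph{singular} if some nontrivial power of it centralizes a non-abelian free subgroup. A \emph{snowflake system} consists of finitely many singular elements $z_i$ ($i\in I\ne\emptyset$), real weights $\ell_i>0$, and for each $i$ a relation
$$z_i^{n_i}=u_iv_i,\qquad \langle u_i,v_i\rangle\cong\Z^2,\qquad n_i\ge1,$$
in which $u_i$ and $v_i$ are conjugate to powers $z_{j(i)}^{a_i}$ and $z_{k(i)}^{b_i}$ with
$$|a_i|\,\ell_{j(i)}+|b_i|\,\ell_{k(i)}\le n_i\ell_i .$$
\end{defn}

\noindent\textbf{Notations.} One-relator groups are finitely generated, and automatic means synchronously automatic \cite{Ep92}. We write $d$ for a word metric, $|g|=d(1,g)$, and $[x,y]=x^{-1}y^{-1}xy$. For a word $u$, we write $\bar u$ for the element it represents and $u(t)$ for the element represented by its prefix of length $\min(t,|u|)$.

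Our main results are the following.

\begin{thm}\label{thm:main}
For a one-relator group $G$, the following are equivalent.
\begin{enumerate}
\item $G$ is automatic.
\item $G$ is quasi-isometric to an automatic group or to a CAT(0) space.
\item $G$ contains no $\BS(m,n)$ with $|m|\neq|n|$ and no snowflake system.
\item $G$ has a convex length function.
\end{enumerate}
\end{thm}

\begin{thm}\label{thm:algorithm}
There is an algorithm which decides whether a given one-relator presentation defines an automatic group, and if so produces an automatic structure.
\end{thm}

\begin{cor}\label{cor:main}
\begin{enumerate}
\item A one-relator group that acts properly by semisimple isometries on a complete CAT(0) space is automatic.
\item A one-relator group without subgroups $F_2\times\Z$ is automatic if and only if it contains no $\BS(m,n)$ with $|m|\ne|n|$.
\item For $p,q\geq1$, the Gardam-Woodhouse one-relator group
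$$R_{p,q}=\langle x,y,t\mid x^2=y^2,\ t^{-1}x^{2q}t=x^{2p-1}y\rangle$$
is automatic if and only if $p<q$. The automatic group $R_{1,3}$ is not Hopfian.
\end{enumerate}
\end{cor}

The implications (3)$\Rightarrow$(4)$\Rightarrow$(1), and hence Theorem~\ref{thm:algorithm}, use structural results from the preprints \cite{KM1,KM2}. We state these as Theorem~\ref{thm:KM}. The implication (2)$\Rightarrow$(3) does not use them, and holds for every group with a finite aspherical presentation.

In Sect.~\ref{sec:trees} we recall this structure theory and prove (3)$\Rightarrow$(4). In Sect.~\ref{sec:obstruction} we prove (2)$\Rightarrow$(3). In Sect.~\ref{sec:combination} we prove a combination theorem for graphs of groups, which we apply to the peripheral subgroups in Sect.~\ref{sec:peripheral}. In Sect.~\ref{sec:relative} we pass from these subgroups to the whole group. Sect.~\ref{sec:proofs} completes the proofs and lists some questions.

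\section{The trees of a one-relator group and its length functions}\label{sec:trees}

In this section $G$ is a torsion-free one-relator group, so it has a finite aspherical presentation \cite{LS77}. Call $G$ \emph{balanced} if $sa^ms^{-1}=a^n$ with $a\ne1$ forces $|m|=|n|$.

By Kropholler's theorem \cite{Kr90}, a finitely generated subgroup $V\le G$ that commensurates an infinite cyclic subgroup of $V$ is the fundamental group of a finite graph of infinite cyclic groups. In particular,
\begin{equation}\label{eq:vf}
V/Z\text{ is virtually free if $Z$ is an infinite cyclic normal subgroup of }V.
\end{equation}
If such a $V$ is not balanced, it contains some $\BS(m,n)$ with $|m|\ne|n|$ \cite{Le15}. So $G$ is balanced exactly when it has no such subgroup. For the rest of this section we assume that $G$ is balanced.

A \emph{direction} is a commensurability class of infinite cyclic subgroups. We write $[g]$ for the direction of $g\neq1$, and $\Comm(g)$ for its stabilizer under conjugation. A \emph{plane} is a commensurability class of subgroups isomorphic to $\Z^2$. Each plane $T$ has well-defined vector spaces $T\otimes\Q$ and $T\otimes\R$. A direction $[g]$ \emph{lies in} $T$ if a nontrivial power of $g$ belongs to a representative of $T$. By \eqref{eq:vf}, a direction that lies in two planes is singular.

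For $D\le G$, let $\mathcal I(D)$ be the bipartite incidence graph of the directions and planes of $D$. Following \cite[Sect.~4]{KM2}, we define partitions $\mathcal P_0,\mathcal P_1,\dots$ of the set of directions of $D$. The parts of $\mathcal P_0$ are given by the components of $\mathcal I(D)$. For a part $P$, let $H_P$ be its stabilizer in $D$. The graph $Y_i$ has vertex set $\mathcal P_i$. For every $P\in\mathcal P_i$ and every direction $[g]\notin P$ with a representative in $H_P$, it has one \emph{arrow}, labelled $[g]$, from $P$ to the part containing $[g]$. The components of $Y_i$ give $\mathcal P_{i+1}$.

\begin{thm}[Kharlampovich and Miasnikov]\label{thm:KM}
\begin{enumerate}
\item \cite[Theorem A]{KM1} The least malnormal family of subgroups of $G$ that carries all Baumslag-Solitar subgroups, including $\Z^2$, consists of finitely many conjugacy classes of finitely generated subgroups. The group $G$ is hyperbolic relative to this family. We call its members \emph{peripheral}.
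\item \cite[Theorem 2.1, Lemma 3.1]{KM2} The graph $\mathcal I(G)$ is a forest, and the stabilizer of a plane is virtually $\Z^2$.
\item \cite[Sects.~4, 5]{KM2} Let $D$ be peripheral. Then some $\mathcal P_n$ has a $D$-invariant part $R$, and for $i<n$ the subgraph of $Y_i$ on the parts contained in $R$ is a forest, without parallel edges.
\end{enumerate}
\end{thm}

Thus for each $P\in\mathcal P_i$ with $P\subseteq R$ and $i\le n$, the group $H_P$ acts without inversions on a tree $S_P$. This tree is a component of $\mathcal I(D)$ if $i=0$, and of $Y_{i-1}$ otherwise. We call $i$ the \emph{stage} of $P$. Note that $H_R=D$. The next lemma is contained in \cite[Sects.~3, 4]{KM2}, and we include the short argument.

\begin{lem}\label{lem:trees}
An element $1\neq h\in H_P$ is elliptic on $S_P$ if and only if $[h]\in P$, and it fixes no segment of length $5$. At stage $0$ the edge stabilizers are virtually $\Z^2$. At later stages the stabilizer of an arrow from $P'$ is infinite cyclic, its direction is the label of the arrow, and it is hyperbolic on $S_{P'}$.
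\end{lem}

\begin{proof}
The element $h$ fixes $[h]$. If it fixes a plane, then $[h]$ lies in that plane. If it fixes $[a]$, then $h^2$ commutes with a power of $a$, so $[h]$ and $[a]$ are equal or lie in a common plane. Hence the fixed set of $h$ in $\mathcal I(D)$ is within distance $2$ of $[h]$. In $Y_i$, the element $h$ fixes the part containing $[h]$, and every other fixed part is joined to this one by an arrow. This proves the first sentence. The second follows from Theorem~\ref{thm:KM}(2).

The stabilizer of an arrow from $P'$ labelled $[g]$ is $H_{P'}\cap\Comm(g)$. It contains a power of $g$, which is hyperbolic on $S_{P'}$, and it acts faithfully on the axis of this power. Being torsion-free, it is infinite cyclic.
\end{proof}

If $H_P$ is finitely generated, then every vertex or axis of $S_P$ lies in a cocompact invariant subtree. The vertex stabilizers of such a subtree are finitely generated, because the edge stabilizers are.

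\begin{lem}\label{lem:finite}
Up to conjugacy, $G$ has finitely many singular directions, and finitely many planes containing at least two of them. Each plane contains only finitely many singular directions.
\end{lem}

\begin{proof}
Let $A=F_2\times\langle z\rangle\le G$. By malnormality, $A$ and all planes through $[z]$ lie in one peripheral subgroup $D$. Suppose that $A\le H_P$, and let $S\subseteq S_P$ be an invariant subtree. By Lemma~\ref{lem:trees}, a hyperbolic element has cyclic centralizer, so $z$ is elliptic. Its fixed set is bounded, so $A$ fixes a vertex of $S$.

Descending from $R$ through fixed cocompact subtrees, we conjugate $A$ into one of finitely many finitely generated groups $H_P$ of stage $0$. Then $[z]\in P$. Since $A$ fixes no edge, $[z]$ belongs to every invariant subtree of $S_P$. So one cocompact subtree contains all the singular directions of $P$, and all the paths between them. Plane vertices have finite valence in it, by Theorem~\ref{thm:KM}(2).
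\end{proof}

\begin{lem}\label{lem:alternative}
Let $I\neq\emptyset$ be finite, and let $\mathcal R$ be a finite set of pairs $(i,c)$ with $i\in I$ and $0\ne c\in\R_{\ge0}^I$. Then one of the following holds.
\begin{enumerate}
\item Some $\ell\in\R_{>0}^I$ satisfies $\ell_i<c\cdot\ell$ for all $(i,c)\in\mathcal R$.
\item There are $\emptyset\neq J\subseteq I$ and $\ell\in\R_{>0}^J$ such that each $i\in J$ occurs in a pair $(i,c)\in\mathcal R$ with $c$ supported on $J$ and $c\cdot\ell\le\ell_i$.
\end{enumerate}
\end{lem}

\begin{proof}
For $N\geq1$ and $x\in\R^I_{>0}$, let $\Phi_N(x)_i$ be the minimum of $N\min_jx_j$ and the numbers $c\cdot x$ with $(i,c)\in\mathcal R$. The map $\Phi_N$ is continuous and homogeneous, and the ratios of the coordinates of $\Phi_N(x)$ are bounded independently of $x$. Brouwer's theorem gives $x^N$ with least coordinate $1$ and $\Phi_N(x^N)=\lambda_Nx^N$. If some $\lambda_N>1$, then (1) holds.

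Otherwise, pass to a subsequence with $x^N\to\ell\in[1,\infty]^I$, and let $J$ be the nonempty set of finite coordinates. For $i\in J$ and large $N$ we have $\Phi_N(x^N)_i\le x_i^N<N$. So the minimum is attained by a pair in $\mathcal R$, which we may take independent of $N$. In the limit we get (2).
\end{proof}

\begin{prop}\label{prop:length}
If the balanced group $G$ has no snowflake system, then it has a convex length function.
\end{prop}

\begin{proof}
Let $z_i$ ($i\in I$) represent the conjugacy classes of singular directions. Three distinct singular directions in a common plane give, after conjugation, a relation $z_i^n=uv$. Here $\langle u,v\rangle\cong\Z^2$, and $u,v$ are conjugate to some $z_j^a,z_k^b$. With it we associate the inequality $n\ell_i<|a|\ell_j+|b|\ell_k$. By Lemma~\ref{lem:finite} there are finitely many triples up to conjugacy. The second alternative of Lemma~\ref{lem:alternative} would be a snowflake system, so the inequalities have a positive solution. As $G$ is balanced, the solution extends by (L1) to a function $\ell$ on all singular elements.

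Let $T$ be a plane. The vectors $\pm z/\ell(z)$, for the singular directions $[z]$ in $T$, are in strictly convex position. So there is a strictly convex norm on $T\otimes\R$ that agrees with $\ell$ on these directions. The stabilizer of $T$ acts on $T\otimes\R$ through a finite group, and by averaging we make the norm invariant. Make one such choice in each conjugacy class of planes. A non-singular direction lies in at most one plane, so these norms consistently define $\ell$ on every direction that lies in a plane. On each remaining conjugacy class of directions, choose any positive value and extend by (L1).
\end{proof}

\section{Non-automaticity in the presence of a snowflake system}\label{sec:obstruction}

A \emph{coherent combing} of a finitely generated group assigns to each element $x$ a time $\tau(x)\in\N$ and a sequence $\sigma_x(0),\sigma_x(1),\dots$, equal to $x$ from time $\tau(x)$ on. For some constant $K$ we require:
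\begin{enumerate}
\item[(C1)] $d(\sigma_x(t),\sigma_x(t+1))\le K$;
\item[(C2)] $d(\sigma_x(t),\sigma_y(t))\le Kd(x,y)$ and $|\tau(x)-\tau(y)|\le Kd(x,y)$;
\item[(C3)] if $y=\sigma_x(t)$ with $t\le\tau(x)$, then $|\tau(y)-t|\le K$, and $d(\sigma_y(s),\sigma_x(s))\le K$ for $s\le t$.
\end{enumerate}
Compare \cite{EW23}. It is \emph{based} if $\sigma_x(0)=1$ for all $x$. By (C2) and (C3),
\begin{equation}\label{eq:qg}
|s-t|\le Kd(\sigma_x(s),\sigma_x(t))+2K\qquad(s,t\le\tau(x)).
\end{equation}

An automatic structure with uniqueness gives a based coherent combing. Indeed, the bound on lengths in (C2) follows by pumping in the multiplier automata, and (C3) holds because each prefix of an accepted word extends by boundedly many letters to an accepted word. Geodesics from a point of a CAT(0) space have the same properties, and quasi-isometries preserve them after a change of $K$. So condition (2) of Theorem~\ref{thm:main} provides a based coherent combing.

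\begin{prop}\label{prop:obstruction}
Let $G$ have a finite aspherical presentation and a based coherent combing. Then $G$ contains no $\BS(m,n)$ with $|m|\ne|n|$ and no snowflake system.
\end{prop}

The extremal argument below is a form of coarse differentiation, as used for diamond graphs in \cite{LR10}.

\begin{proof}
Let $X$ be the universal cover of the presentation complex. Every loop $\gamma$ in $X$ bounds a unique cellular $2$-chain, its \emph{filling}. Summing the ladders between the combing lines of consecutive vertices shows that, for a constant $K'$,
\begin{equation}\label{eq:support}
\text{the filling of $\gamma$ lies within $K'$ of the lines $\sigma_q$, where $q$ is a vertex of $\gamma$.}
\end{equation}
The same ladders give a quadratic Dehn function. By Gersten's theorem \cite{Ge92a}, a group with a finite aspherical presentation and a polynomial Dehn function has no $\BS(m,n)$ with $|m|\ne|n|$. It remains to exclude snowflake systems.

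\smallskip\noindent\emph{Step 1: triangles.} Let $T=\langle u,v\rangle\cong\Z^2$. Fix words for $u$ and $v$, and let $c$ be the filling of $[u,v]$. Its image in $T\backslash X$ generates $H_2(T)$, so it is nonzero. For $a,b\in T$ spelled by arbitrary words, the filling of $[a,b]$ projects to $\det(a,b)$ times this cycle. Hence $|\det(a,b)|\le C(|a|+|b|)^2$. Taking $b=u^{|a|}$ and $b=v^{|a|}$ shows that $T$ is undistorted in $G$.

Put $z=uv$, and spell it by concatenating the two words. The triangle with vertices $1,u^m,z^m$ is filled, up to sign, by the sum of the translates $gc$ over the unit squares $g\in T$ inside it. The locally finite cycle $\sum_{g\in T}gc$ is nonzero and $T$-invariant. So the filling of the triangle has a nonzero coefficient on a cell at bounded distance from each point of $T$ that lies far enough inside it. We enlarge $K'$ to absorb this distance.

\smallskip\noindent\emph{Step 2: admissible segments.} Suppose that there is a snowflake system. After replacing all the $z_i$ by a common power, each $z_i$ centralizes a free group of rank two. A \emph{segment of size} $r$ is a pair $(x,xz_i^k)$ with $r=|k|\ell_i$.

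Take a segment of size $r=mn_i\ell_i$, and write $z=z_i^{n_i}=uv$. The segment is the base of a triangle with vertices $x,xu^m,xz^m$. Up to a bounded right multiplication, the two other sides are segments. The sum of their sizes is at most $r$. Choose $C_0$ so that, for large $r$, the triangle and these segments lie within $(C_0-1)r$ of $x$. Put $A=2KC_0$.

For $s\in\N$, let $d_s(x,y)=d(\sigma_x(s),\sigma_y(s))$. A segment $(x,y)$ of size $r$ is \emph{$s$-admissible} if $s\le\tau(x)-Ar$. By (C2),
\begin{equation}\label{eq:inherit}
\parbox{0.82\textwidth}{if $(x,y)$ is $s$-admissible of size $r$, then so is every segment of size at most $r/2$ that starts within $C_0r$ of $x$.}
\end{equation}
Let $\delta$ be the upper limit, as $r\to\infty$, of the supremum of $d_s(x,y)/r$ over all $s$ and all $s$-admissible segments of size $r$. We claim that $\delta>0$.

Suppose that $\delta=0$. Consider a triangle $1,u^m,z^m$ as above, with $m$ large. At least $c_1m^2$ points $p\in T$ lie inside it at distance at least $c_1m$ from its boundary, for some $c_1>0$. By Step 1 and \eqref{eq:support}, each such $p$ is within $K'$ of some $\sigma_q(t)$ with $q$ on the boundary, and $\tau(q)-t\ge c_2m$ for some $c_2>0$.

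Cut the sides into a fixed large number $N$ of nearly equal pieces, with initial points $q_1,\dots,q_N$. If $N$ is large enough and $q$ belongs to the $j$th piece, then $(q_j,q)$ is within bounded distance of a $t$-admissible segment. Since $\delta=0$, the point $p$ is within $o(m)$ of $\sigma_{q_j}$. Each of these $N$ lines has length $O(m)$, and $T$ is undistorted. So their $o(m)$-neighbourhoods contain only $o(m^2)$ points of $T$, a contradiction.

\smallskip\noindent\emph{Step 3: an extremal segment.} Choose $\eta>0$ so that $\eta|\tau(x)-\tau(y)|\le\delta r/2$ for every segment of size $r$. Put
$$W_s(x,y)=\bigl(d_s(x,y),\ \eta(\tau(y)-\tau(x))\bigr)\in\R^2 .$$
Its Euclidean norm $|W_s|$ is a pseudometric on $G$, bounded by a multiple of $d$. Define $\mu$ as we defined $\delta$, with $|W_s|$ in place of $d_s$. Then $\delta\le\mu<\infty$.

Choose a sequence of times $s$ and $s$-admissible segments $(x,y)$, of sizes $r\to\infty$, with
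$$W_s(x,y)=r(\alpha,\eta\beta)+o(r),\qquad |(\alpha,\eta\beta)|=\mu .$$
The choice of $\eta$ gives $\alpha>0$. We pass to a subsequence, move $y$ a bounded distance, and invert a relation if necessary. We may then assume that $y=xz^m$, where $z=uv$ is one fixed relation of the system.

Let $F$ be a free group of rank two that centralizes $z$, and let $h\in F$ have length $O(\log r)$ in $F$. Consider the \emph{upper path}
$$x\to xh\to xhu^m\to xhz^m\to xz^m=y .$$
For a vertex $q$ of this path, let $\theta(q)$ be the size travelled from $x$ to $q$, where the two short connecting pieces count as zero. Then $\theta(y)\le r$. Cut the sides into pieces of size at most $r/2$ and apply \eqref{eq:inherit}. This gives
$$|W_s(x,q)|\le\mu\theta(q)+o(r),\qquad |W_s(q,y)|\le\mu(r-\theta(q))+o(r).$$
The vector $W_s(x,q)+W_s(q,y)$ has the same second coordinate as $W_s(x,y)$, and its first coordinate is at least as large. So all these inequalities are equalities up to $o(r)$, and strict convexity of the Euclidean norm yields
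\begin{equation}\label{eq:affine}
d_s(x,q)=\alpha\theta(q)+o(r),\qquad \tau(q)-\tau(x)=\beta\theta(q)+o(r).
\end{equation}
The same argument along the base applies to its midpoint $w=xz^{\lfloor m/2\rfloor}$, and gives
\begin{equation}\label{eq:mid}
d_s(x,w)=\alpha r/2+o(r),\qquad \tau(w)-\tau(x)=\beta r/2+o(r).
\end{equation}

\smallskip\noindent\emph{Step 4: the contradiction.} Fix a small $\varepsilon>0$, and put $p_h=xhz^{\lfloor m/2\rfloor}u^{\lfloor\varepsilon m\rfloor}$. There are at least $r^3$ choices of $h$ of length $O(\log r)$. They give distinct points $p_h$, all within $C_0r$ of $x$. The base has $O(r)$ vertices. By \eqref{eq:qg}, the $K'$-neighbourhoods of their combing lines contain only $O(r^2)$ points within $C_0r$ of $x$. Choose $h$ so that $p=p_h$ is not one of these points.

Consider the loop formed by the upper path and the base. Its filling is the sum of the filling of the triangle $xh,xhu^m,xhz^m$ and the filling of a translate of $[h,z^m]^{\pm1}$. The latter is a sum of fillings of commutators of $z$ with generators of $F$, and lies within $O(\log r)$ of the base. It therefore cannot cancel the cell near $p$ given by Step 1.

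By \eqref{eq:support} and the choice of $h$, the point $p$ is within $K'$ of some $\sigma_q(t)$, where $q$ is on the upper path and $t\le\tau(q)$. We have $t=\tau(p)+O(1)$, and this exceeds $s$ for large $r$, by admissibility. So (C1)--(C3) give
\begin{equation}\label{eq:flow}
d_s(p,q)=O(1),\qquad d(p,q)\le K(\tau(q)-\tau(p))+O(1).
\end{equation}

In what follows, the constants in $O(\varepsilon r)$ do not depend on $\varepsilon$, and $r$ is large in terms of $\varepsilon$. We have $d(p,w)=O(\varepsilon r)$. By \eqref{eq:flow} and \eqref{eq:mid}, $d_s(x,q)=\alpha r/2+O(\varepsilon r)$. Since $\alpha>0$, \eqref{eq:affine} gives $\theta(q)=r/2+O(\varepsilon r)$. The second equations in \eqref{eq:affine} and \eqref{eq:mid} now give $\tau(q)-\tau(p)=O(\varepsilon r)$. By \eqref{eq:flow}, we get $d(w,q)=O(\varepsilon r)$.

But $\langle u,v\rangle$ is undistorted, so the distance from $w$ to the upper path is at least $c_3r$, with $c_3>0$ independent of $\varepsilon$. For small $\varepsilon$ this is a contradiction.
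\end{proof}

\section{Coset structures and a combination theorem}\label{sec:combination}

We use automatic coset systems \cite{HH99}. Alphabets are finite and may contain letters representing $1$, which serve as pauses and markers.

\begin{defn}
Let $V$ be finitely generated and $E\le V$. An \emph{$E$-structure} on $V$ is a regular language $L$ that contains the empty word, maps bijectively onto $E\backslash V$, and has the following property. There is a constant $K$ such that $d(au(t),w(t))\le K$ for all $t$, whenever $u,w\in L$, $a\in E$ and $d(a\bar u,\bar w)\le1$.
\end{defn}

Write each $x\in V$ as $x=\pi(x)\bar u_x$, with $\pi(x)\in E$ and $u_x\in L$. We call $\pi$ the \emph{projection}. The following facts are routine.

\begin{enumerate}
\item[(E1)] Fix $b\in V$. For $u\in L$, the element $\pi(\bar ub)$ and the integer $|u_{\bar ub}|-|u|$ take finitely many values, and a finite automaton reading $u$ computes them. This follows by tracking word differences and pumping, as for multiplier automata.
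\item[(E2)] The paths $\sigma_x(t)=\pi(x)u_x(t)$, with $\tau(x)=|u_x|$, form a coherent combing, by the argument of Sect.~\ref{sec:obstruction}. In particular $\pi$ is a Lipschitz retraction onto $E$, and it is constant up to bounded error along each $\sigma_x$.
\item[(E3)] If $E=\langle c\rangle$ is infinite cyclic, then the words $c^ku$ with $k\in\Z$ and $u\in L$ form an automatic structure on $V$.
\item[(E4)] Let $V$ act freely, with finitely many orbits, on the vertices of a connected locally finite graph. Suppose that each vertex is assigned, $E$-equivariantly, a path with bounded steps that ends at it. Suppose that the starting points lie in finitely many $E$-orbits, and that paths to adjacent vertices fellow travel synchronously. Label each step by its $V$-orbit. If the labels of the paths issuing from each starting point form a regular language, then $V$ has an $E$-structure. To obtain it, keep the paths that start at chosen $E$-orbit representatives and end in one $V$-orbit.
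\end{enumerate}

Consider a finite graph of finitely generated groups, with fundamental group $H$ and Bass-Serre tree $S$. For an oriented edge $e$, let $G_e$ be the edge group and $V_e$ the terminal vertex group. Suppose that each oriented edge $e$ has a $G_e$-structure $L_e$ on $V_e$, with projection $\pi_e$. Suppose that it also has a \emph{length} $\|\cdot\|_e:G_e\to\N$, which is symmetric, subadditive, zero only at $1$, and at least a constant multiple of a word length. The lengths for $e$ and for its reverse $\bar e$ may differ.

We call these data \emph{contracting} if there are $\lambda<1$ and $C$ such that
\begin{equation}\label{eq:contract}
\|\pi_e(x)^{-1}\pi_e(xb)\|_e\le\lambda\|b\|_{e'}+C
\end{equation}
whenever $e'$ starts where $e$ ends, $x\in V_e$, $b\in G_{e'}\le V_e$, and $x\notin G_e$ in the case $e'=\bar e$. The last condition says that $G_e$ and $xG_{e'}x^{-1}$ are the stabilizers of two different edges of $S$.

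\begin{thm}\label{thm:combination}
Suppose that the data are contracting. Let $E\le H$ be either
\begin{enumerate}
\item[(i)] a subgroup of a vertex group that has an $E$-structure, or
\item[(ii)] generated by an element that is hyperbolic on $S$.
\end{enumerate}
Then $H$ has an $E$-structure.
\end{thm}

The underlying normal forms are the usual ones, as in \cite{BGSS91,HHRS}. The difficulty is that a small change at the end of a normal form may travel all the way back along it, altering the length of every syllable. We correct for this by a clock.

\begin{proof}
Let $\Omega$ be the tree of Cayley graphs $\Omega_\nu$, indexed by the vertices $\nu$ of $S$. Its vertices are the elements of the fundamental groupoid that start at a base vertex. The group $H$ acts on them freely, with finitely many orbits. In case (i), orient $S$ away from the given vertex, which we call the root. In case (ii), orient it away from one end of the axis of $E$.

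Each $\Omega_\nu$ other than the root is attached to its parent along a coset $B_\nu\subseteq\Omega_\nu$ of some $G_e$. Give $B_\nu$ the metric $\delta$ induced by $\|\cdot\|_e$. For the root, put $B_\nu=E$. The given structures assign to each $x\in\Omega_\nu$ a path in $\Omega_\nu$ from a point $\pi(x)\in B_\nu$ to $x$.

For $y\in B_\nu$ with $\nu$ not the root, cross the attaching edge from $y$ to the parent. Let $f(y)$ be the start of the path to the point reached, and let $u(y)$ be the label of that path. After enlarging $C$ to an integer, for $y,y'\in B_\nu$ we have
\begin{equation}\label{eq:back}
\delta(f(y),f(y'))\le\lambda\delta(y,y')+C,\qquad \bigl||u(y)|-|u(y')|\bigr|\le C\delta(y,y').
\end{equation}
When the parent is the root, the first inequality is replaced by a Lipschitz bound.

\smallskip\noindent\emph{The clock.} Fix an integer $M\ge(C+1)/(1-\lambda)$. Let $\kappa$ be an $\N$-valued function that is $M$-Lipschitz on each $B_\nu$ and zero on the root set. For $y\in B_\nu$ put
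$$\kappa^*(y)=\kappa(f(y))+|u(y)|,\qquad \Psi\kappa(y)=MC+1+\min_{y'\in B_\nu}\bigl(\kappa^*(y')+M\delta(y,y')\bigr).$$
The function $\Psi\kappa$ is again $M$-Lipschitz. By \eqref{eq:back},
$$|\kappa^*(y)-\kappa^*(y')|\le(M-1)\delta(y,y')+MC .$$
So the minimum is attained with $\delta(y,y')\le MC$, and
\begin{equation}\label{eq:wait}
1\le\Psi\kappa(y)-\kappa^*(y)\le MC+1 .
\end{equation}

Choose $r$ with $\lambda(r+MC)+C\le r$. The \emph{profile} of $\kappa$ at $y$ is the function $b\mapsto\kappa(yb)-\kappa(y)$ on the $r$-ball of the edge group. There are finitely many possible profiles. The map $f$ sends the $(r+MC)$-ball about $y$ into the $r$-ball about $f(y)$, unless $f(y)$ is in the root set, where $\kappa=0$. Suppose that $\kappa=\Psi\kappa$ on the $r$-ball about $y$. Then the profile at $y$ and the number $\kappa(y)-\kappa^*(y)$ are determined by three things: the types of the two edges, the profile at $f(y)$, and the data (E1) for $u(y)$ and the elements $b$ of length at most $r+MC$. Hence a finite automaton can compute them while reading $u(y)$.

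\smallskip\noindent\emph{Case (i).} Put $\kappa=0$ on the root set, and define $\kappa=\Psi\kappa$ inductively on the other sets $B_\nu$. For $x\in\Omega$, form the backward sequence $\pi(x),f\pi(x),f^2\pi(x),\dots$, which ends in the root set. Traverse it forwards. To go from $f(y)$ to $y$, read $u(y)$, cross the edge, and pause so that the total time taken is $\kappa(y)-\kappa(f(y))$. This is possible by \eqref{eq:wait}. Finish with the path from $\pi(x)$ to $x$.

The labels of these paths are the reduced words $u_0e_1u_1\cdots e_nu_n$, with $u_0$ in the given $E$-structure and $u_i\in L_{e_i}$, and with pauses computed by a finite automaton. Here reduced means that $u_i$ is nonempty if $e_{i+1}=\bar e_i$. So the labels form a regular language.

Let $x,x'$ be adjacent. If they lie in different vertex spaces, one path is a bounded extension of the other. Otherwise $\pi(x)$ and $\pi(x')$ are boundedly close. By \eqref{eq:back}, all corresponding terms of the two backward sequences are then uniformly close. Since $\kappa$ is Lipschitz, the two paths reach these terms at uniformly close times. Between them, the paths fellow travel inside a vertex space. Now (E4) applies.

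\smallskip\noindent\emph{Case (ii).} Let $B_j$ ($j\in\Z$) be the sets $B_\nu$ along the axis, and choose an $E$-invariant family of points $o_j\in B_j$. On $B_j$ put $\kappa_0(y)=M\delta(y,o_j)$, and let $\kappa_{n+1}=\min(\kappa_0,\Psi\kappa_n)$. These functions are $\N$-valued, $M$-Lipschitz and $E$-invariant, and they decrease with $n$. Their limit satisfies $\kappa=\min(\kappa_0,\Psi\kappa)$. By \eqref{eq:back} and \eqref{eq:wait}, there are constants $C_1,C_2$ such that for $y\in B_j$,
$$\delta(f(y),o_{j-1})\le\lambda\delta(y,o_j)+C_1,\qquad \Psi\kappa(y)\le(M-1)\delta(y,o_j)+C_2 .$$

Call $y\in B_j$ \emph{initial} if $\delta(y,o_j)\le\varrho$, where $\varrho=r+C_2+(C_1+1)/(1-\lambda)$. Then $f$ sends initial points to initial points. It brings every other point of $B_j$ at least one unit closer to the chosen family. Also $\kappa=\Psi\kappa$ on the $r$-ball about every non-initial point of $B_j$. Extend $\kappa$ off the axis by $\kappa=\Psi\kappa$.

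Every backward sequence reaches an initial point. Stop it at the first one, and define the paths as in case (i). The initial points lie in finitely many $E$-orbits, and $\kappa$ is bounded on them. Requiring that the next entry point be non-initial excludes finitely many first syllables, so the language is regular. For adjacent endpoints, once one backward sequence stops, the other stops after boundedly many steps of bounded length. So the paths fellow travel as before, and (E4) applies.
\end{proof}

\section{Automaticity of the peripheral subgroups}\label{sec:peripheral}

Throughout this section, $G$ is a torsion-free one-relator group with a convex length function $\ell$. By (L1) and (L2) it is balanced. We fix a peripheral subgroup $D$ and use the notation of Sect.~\ref{sec:trees}. Our aim is the following.

\begin{prop}\label{prop:peripheral}
Let $P\subseteq R$ be a part such that $H_P$ is finitely generated. Then $H_P$ has an $E$-structure for every infinite cyclic subgroup $E\le H_P$. In particular, $D$ is automatic.
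\end{prop}

The last assertion follows from the first by (E3). We need two lemmas. The first uses a counting function of the kind introduced by Brooks \cite{Br81}.

\begin{lem}\label{lem:fibre}
Let $1\neq c\in D$, and suppose that $V=\Comm_D(c)$ is finitely generated.
\begin{enumerate}
\item $V$ has a $\langle c\rangle$-structure, and some power $z\ne1$ of $c$ generates a normal subgroup of $V$.
\item Let $\mathcal T$ be a union of finitely many $V$-orbits of planes through $[z]$. For each $T\in\mathcal T$, let $\xi_T:T\otimes\Q\to\Q$ be linear with $\xi_T(z)=1$, and suppose that the kernels are permuted by $V$. Let $E$ be the stabilizer in $V$ of some $T\in\mathcal T$. Then $V$ has an $E$-structure with the following property. Let $T'$ be a fixed representative of a plane in $\mathcal T$, let $b\in T'$, and let $x\in V$ be such that $xT'x^{-1}$ does not represent $T$. Then $\pi(x)^{-1}\pi(xb)$ is within bounded distance of some $z^k$ with $|k|=|\xi_{T'}(b)|+O(1)$, uniformly in $x$ and $b$.
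\end{enumerate}
\end{lem}

\begin{proof}
Since $G$ is balanced, the finitely many generators of $V$ normalize a common $\langle z\rangle$. By \eqref{eq:vf}, $V/\langle z\rangle$ acts properly and cocompactly, without inversions, on a locally finite tree $\Sigma$. Its second cohomology with coefficients in the sign-twisted module $\Q$ vanishes. So $V$ acts by isometries on $\R$, preserving $\Q$, with $z$ acting as the unit translation. The diagonal action on $\Sigma\times\R$ is proper and cocompact, and hence free. We apply (E4) to the vertex set $\Sigma^0\times\frac1q\Z$, for a sufficiently divisible $q$. The second coordinate is called height.

For (1), let $A$ be a vertex of $\Sigma$ fixed by $c$. The path to $(y,h)$ follows the geodesic from $A$ to $y$ at constant height $h$. This clearly satisfies (E4).

For (2), each $T'\in\mathcal T$ has an axis $A_{T'}$ in $\Sigma$, and its stabilizer acts cocompactly on $A_{T'}\times\R$. Different planes have different axes. These axes are periodic and form a locally finite family, so there is $N$ such that no two share a segment of length $N$. The kernel of $\xi_{T'}$ determines a rational slope on $A_{T'}\times\R$. Give an oriented segment of length $N$ in $A_{T'}$ this slope as its weight. Give all other segments of length $N$ weight $0$. The weights are $V$-invariant, up to the sign by which $V$ acts on $\R$.

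Put $A=A_T$. For $y\in\Sigma^0$, let $y_0,\dots,y_n=y$ be the geodesic from $A$ to $y$. Let $\phi(y)$ be the sum of the weights of its subsegments of length $N$. The path to $(y,h)$ is
$$i\longmapsto\bigl(y_i,\ h-\phi(y)+\phi(y_i)\bigr).$$
These paths are $E$-equivariant. They are characterized by conditions on $N$ consecutive steps, together with the condition that the first step leaves $A$. So their labels form a regular language. For adjacent endpoints, the two geodesics are both trivial or one extends the other, and the heights differ boundedly. So (E4) applies.

Finally, let $A'\ne A$ be one of the axes. Its projection to $A$ has diameter at most $N$. Along $A'$, the function $\phi$ is affine with the prescribed slope, up to a uniformly bounded error. So as $(y,h)$ moves in $A'\times\R$, the starting point $(y_0,h-\phi(y))$ moves boundedly in $A$, and its height changes by $\pm\xi$ of the displacement, up to a bounded error. This is the last assertion.
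\end{proof}

\begin{lem}\label{lem:sublinear}
Let a finitely generated group $V$ act on a tree, without inversions, so that no nontrivial element fixes a segment of length $5$. Let $E$ and $E'=\langle b\rangle$ be infinite cyclic subgroups, at least one of them hyperbolic. Let $\pi$ be the projection of an $E$-structure. Then for each $\varepsilon>0$ there is $C$ such that
$$d(\pi(x),\pi(xb^{\pm n}))\le\varepsilon n+C$$
for all $n\geq0$ and all $x\in V$ with $E\cap xE'x^{-1}=1$.
\end{lem}

\begin{proof}
By (E2) we may assume that $n$ is large. Put $y=xb^{\pm n}$. Consider the quadrilateral formed by $\sigma_x$, $\sigma_y$, the segment of $E$ from $\pi(x)$ to $\pi(y)$, and the segment of $xE'$ from $x$ to $y$. Both segments have length $O(n)$. After a left translation, one of them, say $I$, runs from $1$ to $g^m$, where $g$ is a hyperbolic generator of $E$ or $E'$ and $0\le m=O(n)$. Call the other segment $J$.

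Fix a vertex $o$ of the axis of $g$. Let $p(v)\in\R$ be the position of the projection of $vo$ to this axis, scaled so that $p(g^j)=j$. The function $p$ is Lipschitz, and we extend it linearly over edges.

The diameter of $p(J)$ is uniformly bounded. This is clear if the subgroup belonging to $J$ is elliptic. If it is hyperbolic, a long overlap of the two axes would make the commutator of the two generators fix a long segment. They would then commute and have a common power, contrary to the hypothesis.

Call a path of length at most $N$ \emph{active} if its $p$-image has diameter greater than $5$. There is $\varrho(N)$ such that every vertex $v$ of an active path is within $\varrho(N)$ of $g^{\lfloor p(v)\rfloor}$. Indeed, take $v$ on the path with $p(v)$ least. For some $s$ with $|s|\le N$, the segment $v[o,so]$ contains the segment of length $5$ of the axis that starts at position $p(v)$. So $g^{-\lfloor p(v)\rfloor}v$ takes one of finitely many segments of length $5$ to one of finitely many others. This leaves finitely many possibilities for that element.

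Fix a large constant $\Lambda$, independent of $N$. If one of $\sigma_x,\sigma_y$ has length at most $\Lambda n$, both have length $O(n)$ by (C2). In that case we use all of both, together with $J$. Otherwise we use their subpaths of length $\Lambda n$ adjacent to $I$, and join the far ends by a geodesic. By (C2), its length is $O(n)$ with a constant independent of $\Lambda$. By \eqref{eq:qg}, it is at distance at least $n$ from $I$ once $\Lambda$ is large. In either case we obtain a path from $1$ to $g^m$, whose $p$-image covers $[0,m]$.

Cut this path, apart from $J$, into $O(n/N+1)$ pieces of length at most $N$. The inactive pieces and $J$ cover a set of measure $O(n/N+1)$. For large $n$, no active piece of the joining geodesic has $p$-image meeting $[0,m]$. So for all $\theta\in[0,m]$ outside a set of measure $O(n/N+1)$, the point $g^{\lfloor\theta\rfloor}$ is within $\varrho(N)+O(1)$ of $\sigma_x$ or of $\sigma_y$.

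One of these two paths contains $1$ and the other contains $g^m$. Hence they come within $O(n/N+\varrho(N)+1)$ of each other. By (E2), the same bound holds for $d(\pi(x),\pi(y))$. Choose $N$ large in terms of $\varepsilon$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:peripheral}]
We use induction on the stage of $P$. Let $E=\langle c\rangle$, and let $S\subseteq S_P$ be a cocompact invariant subtree that contains the axis of $c$ or a vertex fixed by $c$. In the elliptic case at stage $0$, we take this vertex to be $[c]$. Its stabilizer has an $E$-structure, by Lemma~\ref{lem:fibre}(1) at stage $0$ and by induction at later stages. By Theorem~\ref{thm:combination}, it suffices to find contracting data on $H_P\backslash S$.

\smallskip\noindent\emph{Stage $0$.} A plane $T$ of $S$ has finitely many neighbours $[z]$ in $S$. By (L1) and (L3), no vector $z/\ell(z)$ lies in the convex hull of the vectors $\pm z'/\ell(z')$ of the other neighbours. So for each edge $([z],T)$ there is a linear map $\xi:T\otimes\Q\to\Q$ with
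$$\xi(z)=1,\qquad \ell(z)\,|\xi(z')|<\ell(z')\quad\text{for all the other neighbours }[z'].$$
By averaging over the finite image of the edge stabilizer, we choose the kernels equivariantly. Put $\zeta_{z,T}=\ell(z)|\xi|$, a seminorm on $T\otimes\R$. By cocompactness there is $\theta\in(0,1)$ with $\zeta_{z,T}(z')\le\theta\ell(z')$ for all these edges and neighbours.

Choose Euclidean norms $|\cdot|_T$ equivariantly, and fix $\lambda\in(\sqrt\theta,1)$. Choose $\varepsilon>0$ so that $\varepsilon|z|_T\le(\lambda^2-\theta)\ell(z)$ for every edge $([z],T)$ of $S$. To the two orientations of an edge we assign the norms
$$N_{z\to T}=\zeta_{z,T}+\varepsilon|\cdot|_T,\qquad N_{T\to z}=\lambda^{-1}\max\Bigl(\varepsilon|\cdot|_T,\ \max_{[z']\ne[z]}N_{z'\to T}\Bigr).$$
The edge group is torsion-free and virtually $\Z^2$. It therefore acts freely on $T\otimes\R$ by affine maps, which are isometries for these norms. Put $\|g\|=\lceil N(g\cdot0)\rceil$ for the relevant norm $N$. It is enough to check \eqref{eq:contract} for $b$ in a finite-index subgroup, since this only changes $C$.

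At a plane vertex $T$, the edge groups have finite index and contain the translation subgroup. Use a finite transversal as the coset structure. If $x=\pi(x)r$ and $b$ is a translation, then $\pi(x)^{-1}\pi(xb)=rbr^{-1}$. So \eqref{eq:contract} follows from equivariance and the inequality $N_{z'\to T}\le\lambda N_{T\to z}$ for $[z']\ne[z]$.

At a direction vertex $[z]$, use Lemma~\ref{lem:fibre}(2). Suppose that we enter from $T$ and leave towards $T'\ne T$. An element $b$ of $T'$ is sent boundedly close to some $z^k$ with $|k|\ell(z)=\zeta_{z,T'}(b)+O(1)$. Since $N_{T\to z}(z)\le\lambda\ell(z)$, we get
$$N_{T\to z}(z^k)\le\lambda\,\zeta_{z,T'}(b)+O(1)\le\lambda N_{z\to T'}(b)+O(1).$$
This is \eqref{eq:contract}.

\smallskip\noindent\emph{Later stages.} The edge groups are infinite cyclic and the vertex groups are finitely generated. So induction provides all the structures $L_e$. By (E2), their projections are $\Lambda$-Lipschitz for the intrinsic word lengths of the edge groups, for some integer $\Lambda\geq1$. Call an oriented edge \emph{forward} if it agrees with its arrow, and \emph{backward} otherwise. Let $\|\cdot\|_e$ be the word length on forward edges, and $2\Lambda$ times the word length on backward edges.

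Let $e,e'$ be consecutive at a vertex $P'$. If $e$ is forward and $e'$ is backward, then \eqref{eq:contract} holds with $\lambda=1/2$ by the choice of scale. In every other case, at least one of the two arrows points out of $P'$. The two arrows then have different labels: outgoing arrows are determined by their labels, which lie outside $P'$, while the labels of incoming arrows lie in $P'$. By Lemma~\ref{lem:trees}, their stabilizers intersect trivially, and one of them is hyperbolic on $S_{P'}$. Lemma~\ref{lem:sublinear}, with $\varepsilon$ small, gives \eqref{eq:contract} with $\lambda=1/2$.
\end{proof}

\section{Automaticity of relatively hyperbolic groups}\label{sec:relative}

Results of the following kind are known under biautomaticity hypotheses \cite{Re01,AC16}. We need a one-sided version. The proof of regularity uses the falsification argument of Neumann and Shapiro \cite{NS95}.

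\begin{prop}\label{prop:relative}
A finitely generated group that is hyperbolic relative to finitely many automatic subgroups is automatic.
\end{prop}

\begin{proof}
Let $X$ be a finite symmetric generating set. Let $D_i$ be the peripheral subgroups, and let $L_i$ be automatic structures with uniqueness on them. Well-order the alphabet $X\sqcup\bigsqcup_i(D_i\setminus1)$ block by block, ordering $D_i$ by the ShortLex order of $L_i$. A word is \emph{normal} if it is the ShortLex least representative of its value. Normal words are relative geodesics, and their subwords are normal. Two $D_i$-letters of paths are \emph{connected} if they lie in the same coset of $D_i$.

We use bounded coset penetration \cite[Theorem 3.23]{Os06}. It gives a constant $\varepsilon$ with the following property. Take two relative $(1,2)$-quasigeodesics without backtracking, whose corresponding endpoints are at $X$-distance at most $1$. Then the vertices of each are within $\varepsilon$ of those of the other. Every peripheral letter of $X$-length greater than $\varepsilon$ is connected to a letter of the other path, and connected letters have $\varepsilon$-close endpoints. We also use:
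\begin{equation}\label{eq:prefix}
\parbox{0.82\textwidth}{if normal words $u_1au_2$ and $w_1bw_2$, read from $1$, have connected letters $a$ and $b$, then $u_1=w_1$.}
\end{equation}
Indeed, $w_1$ followed by at most one letter represents $\overline{u_1a}$. Hence $u_1\le w_1$ in the ShortLex order, and the reverse inequality holds by symmetry.

Choose $Q>3\varepsilon$ larger than the $X$-length of every element of the finite groups $D_i\cap D_j$, $i\neq j$. Call a peripheral letter \emph{long} if its $X$-length exceeds $Q$. The finitely many other letters are \emph{short}. Spell every short letter by a word of one fixed length, and every long letter by its $L_i$-word between two markers. We claim that the spelled normal words form an automatic structure.

\smallskip\noindent\emph{Fellow travelling.} Let $u,w$ be normal, with values at $X$-distance at most $1$. If one is a prefix of the other, there is nothing to prove. Otherwise write $u=pau'$ and $w=pbw'$ with $a\ne b$. By \eqref{eq:prefix}, no letter of $u'$ or $w'$ is connected to a letter of the other word, so all these letters are short. Either $a$ and $b$ both have bounded length, or they lie in one $D_i$ and $a^{-1}b$ is bounded. So their spellings fellow travel and have lengths differing boundedly. After that, each letter takes the same time, and the two relative geodesics are close at equal positions.

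\smallskip\noindent\emph{Regularity.} It suffices to find a finite automaton that accepts only spellings of non-normal words, and accepts all those whose proper subwords are normal. Let $v=v_1\cdots v_n$ be such a minimal non-normal word. There are finitely many with $n=1$, and the pairs of letters from one $D_i$ are easily recognized. In all other cases $v$ is a $(1,2)$-quasigeodesic without backtracking.

Let $w$ be the normal word with $\bar w=\bar v$. Then $w_1\ne v_1$, by minimality. By \eqref{eq:prefix}, no $v_j$ with $1<j<n$ is connected to a letter of $w$, so these letters are short. Since $w$ is geodesic, $v_1$ can be connected only to its first letter, and $v_n$ only to its last. Hence all letters of $w$ have bounded length, with two possible exceptions. If $v_1$ is long, then $w$ starts with $v_1s$. If $v_n$ is long, then $w$ ends with $s'v_n$. Here $|s|,|s'|\le\varepsilon$.

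An automaton can guess $s$, $s'$ and the remaining letters of $w$, and verify $\bar w=\bar v$ using bounded word differences. It can also verify $w<v$. The lengths differ by at most $2$, and if they agree, the first letters decide. When $v_1$ is long, the condition $v_1s<v_1$ is a regular condition on its $L_i$-word, by the multiplier automaton for $s$.
\end{proof}

\section{Proof of the main conclusions and further questions}\label{sec:proofs}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:main}}]
If $G$ has torsion, it is hyperbolic. Then all four conditions hold, with $\ell$ the stable word length. So let $G$ be torsion-free.

The implication (1)$\Rightarrow$(2) is trivial. Proposition~\ref{prop:obstruction} gives (2)$\Rightarrow$(3), and Proposition~\ref{prop:length} gives (3)$\Rightarrow$(4). Under (4), the peripheral subgroups are automatic by Proposition~\ref{prop:peripheral}. So $G$ is automatic, by Theorem~\ref{thm:KM}(1) and Proposition~\ref{prop:relative}.
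\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:algorithm}}]
There is a procedure that halts, and outputs an automatic structure, exactly when a finite presentation defines an automatic group \cite[Chapter 5]{Ep92}. If the relator is a proper power, we just run it. Otherwise $G$ is torsion-free. In parallel with this procedure, we then search for a relation $sa^ms^{-1}=a^n$ with $a\ne1$ and $|m|\neq|n|$, or for a snowflake system. The weights may be taken rational, since they satisfy rational linear inequalities. By Theorem~\ref{thm:main}, exactly one of the two searches succeeds, provided that snowflake systems can be recognized by finite certificates.

Equalities are checked by Magnus's algorithm. An element $z\ne1$ is singular if and only if a nontrivial power of it commutes with elements $x_1,\dots,x_4$ such that $[[x_1,x_2],[x_3,x_4]]\ne1$. This follows from \eqref{eq:vf}, since torsion-free groups that are virtually $\Z$ or $\Z^2$ are metabelian.

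It remains to decide whether two commuting elements $u,v$ generate a cyclic group. We use induction along the Magnus hierarchy \cite[Sect.~IV.5]{LS77}; the case of free groups is clear. The group $G$ embeds effectively in an HNN extension of a torsion-free one-relator group with a shorter relator, and membership in the associated subgroups is decidable. So we can compute the translation lengths $p,q$ of $u,v$ on the Bass-Serre tree. If they are not both zero, then $\langle u,v\rangle$ acts by translations on a line, and it is cyclic exactly when $u^q=v^{\pm p}$. If both are zero, then $u$ and $v$ fix a common vertex. We search for an element conjugating both into the base group, and continue there.
\end{proof}

\begin{proof}[\textbf{Proof of Corollary~\ref{cor:main}}]
In (1), translation length is a convex length function, by the flat torus theorem \cite[II.7.1]{BH99}. In (2), there are no singular elements, and hence no snowflake systems.

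For (3), put $a=x^2$ and $b=x^{-1}y$. Then $R_{p,q}$ is the HNN extension of the Klein bottle group $\langle x,b\mid xbx^{-1}=b^{-1}\rangle$ with $t^{-1}a^qt=a^pb$. The elements $a^pb$ and $a^pb^{-1}$ generate a copy of $\Z^2$, and both are conjugate to $a^q$. So a convex length function satisfies $2p\,\ell(a)<2q\,\ell(a)$, which forces $p<q$.

Conversely, let $p<q$. Choose the flat metric on the Klein bottle in which $a$ and $b$ have lengths $1$ and $\sqrt{q^2-p^2}$. Then $a^q$ and $a^pb$ have the same length. So $R_{p,q}$ is a CAT(0) group \cite[Chapter II.11]{BH99}, and it is automatic by (1).

Finally, as in Wise's example \cite{Wi96}, consider the endomorphism of $R_{1,3}$ given by $x\mapsto x^3$, $b\mapsto b^3$, $t\mapsto t$. Its image contains $a^3$, $t^{-1}a^3t=ab$ and $x^3abx^{-3}=ab^{-1}$. It therefore contains $a^2$, and so $a$, $b$ and $x$. The endomorphism sends $[t^{-1}at,b]$ to $[ab,b^3]=1$, while $[t^{-1}at,b]\neq1$ by Britton's lemma. Hence it is surjective but not injective.
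\end{proof}

The structures built above do not behave well under left multiplication, and Theorem~\ref{thm:main} does not address the other two properties in Baumslag's question. We therefore ask the following.

\begin{ques}
\begin{enumerate}
\item Is every automatic one-relator group biautomatic? Is it CAT(0)?
\item Does every non-automatic one-relator group contain either some $\BS(m,n)$ with $|m|\ne|n|$, or a snowflake system with a single relation?
\item Are residual finiteness and Hopficity decidable for one-relator groups?
\end{enumerate}
\end{ques}

\end{document}
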